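\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qu}[thm]{Question}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\MR}{\mathfrak{M}_{Ric}(n,c,D)}

\begin{document}

\begin{center}
\large Collapsing spheres and the second Betti number
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that every closed simply connected Riemannian manifold is a Gromov--Hausdorff limit of spheres with a uniform lower Ricci curvature bound. We also show that under such a bound, the second Betti number can grow in the limit by at most the drop in dimension. For a manifold with torsion free second homology, these results determine up to an error of 2 how large the dimension of the spheres has to be.
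\end{abstract}

\section{Introduction}

We write $\MR$ for the family of closed connected Riemannian $n$-manifolds with $\Ric\geq c$ and diameter at most $D$, and $\beta_j(X)$ for the dimension of the $j$-th rational \v{C}ech cohomology of a compact metric space $X$. When a sequence $X_i\in\MR$ converges in the Gromov--Hausdorff sense to a space $X$, one would like to know what the topology of the $X_i$ says about $X$. If the $X_i$ are spheres, then $X$ is simply connected \cite{SW,wang}. Our first result shows that for smooth limits there is no other restriction.

\begin{thm}\label{spheres}
\rm Let $X$ be a closed simply connected Riemannian manifold of dimension $k\geq 2$ with $\Ric>c$. In each of the following cases, the standard sphere $\mathbb{S}^n$ carries a sequence of metrics with $\Ric>c$ that converges to $X$ in the Gromov--Hausdorff sense.
\begin{enumerate}[(a)]
\item $X$ is $2$-connected and $n\geq k+2$.
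\item $c<0$, $H_2(X;\mathbb{Z})$ is torsion free, and $n\geq k+\beta_2(X)+2$.
\item $c<0$, $H_2(X;\mathbb{Z})$ is generated by $b$ elements, and $n\geq k+b+7$.
\end{enumerate}
\end{thm}

For instance, $8$-spheres of uniformly positive Ricci curvature can converge to the standard $\mathbb{S}^3\times\mathbb{S}^3$. By (a), the Betti numbers of a limit in degrees three and higher are not controlled by those of the sequence. Our second result shows that degree two is different, and that the term $\beta_2(X)$ in (b) is necessary. We denote Hausdorff dimension by $\dim_H$.

\begin{thm}\label{main}
\rm If $X_i\in\MR$ converges in the Gromov--Hausdorff sense to a space $X$, then
\[ \beta_2(X)-\beta_1(X)+\dim_H X\ \leq\ \liminf_{i\to\infty}\big(\beta_2(X_i)-\beta_1(X_i)+n\big). \]
\end{thm}

Equality holds when Berger spheres collapse to a complex projective space.

\begin{cor}\label{classification}
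\rm A closed connected Riemannian manifold $X$ of dimension $k\geq2$ is a limit of spheres of a fixed dimension with a uniform lower Ricci curvature bound if and only if it is simply connected. If in addition $H_2(X;\mathbb{Z})$ is torsion free, the least dimension $n(X)\geq 3$ of such spheres satisfies
\[ k+\beta_2(X)\ \leq\ n(X)\ \leq\ k+\beta_2(X)+2 .\]
\end{cor}

As far as we know, the earlier results that relate the topology of a collapsing sequence in $\MR$ to that of an arbitrary limit are statements about the fundamental group \cite{SW,KW,wang}. The closest one is Zamora's inequality $\beta_1(X_i)-\beta_1(X)\leq n-k$ for limits that have a $k$-regular point \cite{Z}. Torus fibrations under related assumptions on $\beta_1$ are studied in \cite{HHWZ,PWW}.

Zamora was motivated by the question of whether a limit of tori in $\MR$ has to be a torus. Bru\`e, Naber, and Semola proved this for $n=3$, and in all dimensions under a lower sectional curvature bound \cite{BNS}. Zhou then found limits of $n$-tori that are not manifolds for all $n\geq4$ \cite{zhou-tori}. The proof of Theorem \ref{main} shows that this is the only way in which the answer can be negative, so tori behave very differently from spheres.

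\begin{cor}\label{tori}
\rm Let $X$ be the limit of a sequence $X_i\in\MR$ of manifolds homeomorphic to the $n$-torus. Then the Hausdorff and topological dimensions of $X$ equal the same integer $k$, $\pi_1(X)\cong\mathbb{Z}^k$, and $\beta_2(X)=\binom{k}{2}$. If $X$ is a topological manifold, it is homeomorphic to the $k$-torus.
\end{cor}

\begin{rem}
\rm With no curvature assumption, the approximation by spheres is due to Ferry and Okun \cite{FO}. With a lower sectional curvature bound it fails for most $X$, since the spheres would fiber over $X$ \cite{yamaguchi}. Our construction starts from Anderson's idea of inserting a Schwarzschild metric in a collapsed manifold \cite{anderson-s}; for related surgeries see \cite{SY,RT}. Collapsed fibers are used in \cite{HNW,zhou-bubbles} to produce limits with wild topology. Here the limit is prescribed, and the point is to remove the topology of the sequence one handle at a time.
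\end{rem}

\begin{rem}
\rm By a diagonal argument, Theorem \ref{spheres} also applies to singular spaces. If the $X_i\in\MR$ are simply connected and each $H_2(X_i;\mathbb{Z})$ is generated by $b$ elements, then their limit is a limit of $(n+b+7)$-spheres with a uniform lower Ricci curvature bound. By Theorem \ref{main}, this never happens for a space with $\beta_2=\infty$.
\end{rem}

Our methods leave the following open.

\begin{qu}
\rm Which of the three values allowed by Corollary \ref{classification} does $n(X)$ take? Does torsion in $H_2(X;\mathbb{Z})$ force it to be larger?
\end{qu}

\section{Preliminaries}

This section collects the background. Section 3 contains the construction behind Theorem \ref{spheres}, and the results above are proved in Section 4.

\subsection{Cohomology at a fixed scale}

Let $X$ be a compact metric space and $\mathbb{F}$ a field, which is $\mathbb{Q}$ unless we say otherwise. A \textit{$j$-cochain at scale $s$} is an $\mathbb{F}$-valued function on the ordered $(j+1)$-tuples of points of $X$ of diameter less than $s$. With the usual coboundary $\delta$ and cup product, these cochains have cohomology $H^*_s(X)$. The direct limit as $s\to0$ is the Alexander--Spanier cohomology $H^*(X)$. It agrees with \v{C}ech cohomology, and with singular cohomology if $X$ is a manifold (\cite{spanier}, Chapter 6).

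A $1$-cocycle $\omega$ at any scale can be summed along a fine subdivision of a curve $\gamma$. The result $\int_\gamma\omega$ depends only on the homotopy class of $\gamma$ relative to its endpoints.

Whenever $X_i$ converges to $X$, we fix $\varepsilon_i\to0$ and maps $f_i:X_i\to X$, $h_i:X\to X_i$ that change distances by at most $\varepsilon_i$, and such that both compositions move points by at most $\varepsilon_i$. These maps pull back cochains at scale $s$ to cochains at scale $s-\varepsilon_i$.

\begin{lem}\label{scale}
\rm Assume $X_i$ and $X$ are compact geodesic spaces and $s>10\varepsilon_i$.
\begin{enumerate}[(i)]
\item On cohomology, $h_i^*f_i^*$ and $f_i^*h_i^*$ induce the restriction from scale $s$ to scale $s/2$.
\item The maps $H^1_s(X)\to H^1(X)$ and $f_i^*:H^1_s(X)\to H^1(X_i)$ are injective.
\end{enumerate}
\end{lem}

\begin{proof}
The usual prism operator gives the homotopy in (i). If a $1$-cocycle at scale $s$ equals $\delta\psi$ at some smaller scale, then subdividing geodesics shows that it equals $\delta\psi$ at scale $s$. This proves the first half of (ii). Applying it to $X_i$ and using (i) gives the second half.
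\end{proof}

\begin{thm}\label{pi1}
\rm (Sormani--Wei \cite{SW}, Wang \cite{wang}) The limit $X$ of a sequence $X_i\in\MR$ is semi-locally simply connected, and for large $i$ there is a surjective morphism $\pi_1(X_i)\to\pi_1(X)$.
\end{thm}

It follows that $H^1(X;\mathbb{F})=\operatorname{Hom}(\pi_1(X),\mathbb{F})$, and that this space has finite dimension. If $X$ is a topological manifold, the $f_i$ can be taken continuous, and they induce the surjections.

\subsection{Short loops and Ricci curvature bounds}\label{loops}

Fix $\rho\in(0,1]$, $M\in\MR$, and $o\in M$. Set $B_o:=B(o,100\rho)$, and let $\hat B_o$ be the regular cover of $B_o$ with deck group $L_o:=H_1(B_o;\mathbb{Z})/\text{torsion}$. For $x\in B(o,\rho)$ and $\gamma\in L_o$, let $|\gamma|_x$ be the infimum of the lengths of loops in $B_o$ based at $x$ that represent $\gamma$. This is the distance from $\hat x$ to $\gamma\hat x$ for any lift $\hat x$.

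The closed ball of radius $50\rho$ around a lift $\hat o$ is compact. By the Bishop--Gromov inequality, there is $C_0=C_0(n,c,\rho)$ such that for $\varepsilon\leq\rho$,
\begin{equation}\label{BG}
\text{every $\varepsilon$-separated subset of $B(\hat o,2\rho)$ has at most $C_0\varepsilon^{-n}$ points.}
\end{equation}

The next lemma is an elementary substitute for the theorem of Kapovitch and Wilking (\cite{KW}, Theorem 6) that is used in \cite{Z}.

\begin{lem}\label{propagation}
\rm For each $\varepsilon'\in(0,\rho]$ there is $\varepsilon=\varepsilon(n,c,\rho,\varepsilon')\in(0,\varepsilon']$ with the following property. If $|\gamma|_o<\varepsilon$ and $x\in B(o,\rho)$, then $|j\gamma|_x<\varepsilon'$ for some integer $j\geq1$.
\end{lem}

\begin{proof}
Take an integer $J>C_0(\varepsilon')^{-n}$ and $\varepsilon:=\min\{\varepsilon',\rho/J\}$. Choose the lift $\hat x$ in $B(\hat o,\rho)$. The points $(j\gamma)\hat x$ with $0\leq j\leq J$ lie in $B(\hat o,2\rho)$, so by (\ref{BG}) two of them are at distance less than $\varepsilon'$.
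\end{proof}

The following count combines arguments of Gromov (\cite{gromov}, Chapter 5) and Anderson \cite{anderson-t}.

\begin{lem}\label{packing}
\rm Let $\ell\geq1$ and $\varepsilon\leq\rho$. Assume that for each $x\in B(o,\rho)$ there are $\ell$ linearly independent elements $\gamma\in L_o$ with $|\gamma|_x<\varepsilon$. Then every $\varepsilon$-separated subset of $B(o,\rho)$ has at most $C(n,c,\rho,\ell)\,\varepsilon^{\ell-n}$ points.
\end{lem}

\begin{proof}
Fix $x$, and take independent $\gamma_1,\dots,\gamma_\ell$ with $|\gamma_j|_x<2\varepsilon$. Only finitely many elements of $L_o$ have norm less than $\varepsilon$. Suppose $\gamma\neq0$ is one of them and lies in $\langle\gamma_1,\dots,\gamma_\ell\rangle$. Let $m\geq2$ be the least positive integer with $|m\gamma|_x\geq\varepsilon$, so that $|m\gamma|_x<2\varepsilon$. Replace by $m\gamma$ one of the $\gamma_j$ that appear in $\gamma$ with nonzero coefficient. The new elements are independent and generate a subgroup of the old group that misses $\gamma$. After finitely many steps, all nonzero elements of the group have norm at least $\varepsilon$.

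Choose $\hat x\in B(\hat o,\rho)$. The points $(\sum a_j\gamma_j)\hat x$ with integers $0\leq a_j\leq\rho/(2\ell\varepsilon)$ are $\varepsilon$-separated and lie in $B(\hat o,2\rho)$, and there are at least $(\rho/2\ell\varepsilon)^\ell$ of them. Do this for each $x$ in an $\varepsilon$-separated subset of $B(o,\rho)$, and apply (\ref{BG}) to the union.
\end{proof}

\subsection{Weighted manifolds and handles}

For a Riemannian metric $g$ and a smooth function $\varphi$, we use the Bakry--\'Emery tensor
\[ \Ric(g,\varphi):=\Ric_g+\nabla^2\varphi-\tfrac12\,d\varphi^2 .\]
Its relation with warped products and collapse is discussed in \cite{lott}.

\begin{defn}
\rm A \textit{$c$-admissible structure} on a compact connected manifold $W$ is a pair $(g,\varphi)$, smooth up to the boundary, such that $\Ric(g,\varphi)>cg$ and $\partial W$ is empty or strictly convex. The latter means that the second fundamental form $\II$ is positive definite, with the sign for which this holds for Euclidean balls. We equip $W$ with its intrinsic distance.
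\end{defn}

If $\dim W=k$, $\tilde g=e^{2u}g$, and $\psi=\varphi+(k-2)u$, the standard formulas for a conformal change give
\begin{equation}\label{conformal}
\Ric_{\tilde g}+\tilde\nabla^2\psi=\Ric_g+\nabla^2\varphi-(k-2)\,du^2-2\,du\,d\varphi-(\Delta_\varphi u)\,g ,
\end{equation}
where $\Delta_\varphi u:=\Delta u-\langle\nabla\varphi,\nabla u\rangle$ and products of $1$-forms are symmetric products.

\begin{thm}\label{smale}
\rm (Smale \cite{smale}) Let $X$ be a closed simply connected smooth manifold of dimension at least $6$, and $b$ the least number of generators of $H_2(X;\mathbb{Z})$. Then $X$ is obtained from a disc by attaching $b$ handles of index $2$, followed by handles of index at least $3$. Also, a compact contractible smooth manifold of dimension at least $6$ with simply connected boundary is diffeomorphic to a disc.
\end{thm}

\section{Removing handles}

The goal of this section is the following result. Corners are always understood to be rounded.

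\begin{prop}\label{construction}
\rm Let $X$ be a closed Riemannian manifold with $\Ric>c$. Assume $X$ is obtained from a compact connected manifold $W$ with nonempty boundary by attaching handles of index at least $3$. Then for each $N\geq2$, the manifold $\partial(W\times\mathbb{D}^{N+1})$ carries a sequence of metrics with $\Ric>c$ that converges to $X$.
\end{prop}

The cocore of a handle of index $q$ has codimension $q$. We first cut out thin tubes around the cocores, using a weight to keep the curvature bound. We then turn the weight into a small sphere fiber.

\subsection{The model}

Let $3\leq q\leq k$. On $\mathbb{R}^k=\mathbb{R}^{k-q}\times\mathbb{R}^q$, with coordinates $(x,y)$ and Euclidean metric $g_E$, set $r:=|y|$.

\begin{lem}\label{model}
\rm There are $r_0>1$, $\eta>0$, and smooth functions $u,w,\psi$ of $r\in[r_0,\infty)$ such that the metric $g_0:=e^{2u}(g_E+w\,dr^2)$ on $\{r\geq r_0\}$ satisfies the following.
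\begin{enumerate}[(i)]
\item $u\geq\eta r^{-1/2}$, $w\geq0$, and for each $j\geq 0$ the $j$-th derivatives of $u,w,\psi$ are $O(r^{-1/2-j})$.
\item $\Ric(g_0,\psi)\geq\frac{\eta}{8}\,r^{-5/2}g_E$.
\item The boundary $\{r=r_0\}$ is strictly convex.
\end{enumerate}
\end{lem}

\begin{proof}
For $r>1$ set
\[ V:=1-r^{2-q},\qquad w:=V^{-1}-1,\qquad g_S:=g_E+w\,dr^2,\qquad \varphi:=-\tfrac12\log V .\]
The metric $g_S+V\,d\theta^2$ is the product of $\mathbb{R}^{k-q}$ with the Riemannian Schwarzschild metric of dimension $q+1$, so it is Ricci flat. Hence $\Ric_{g_S}=\nabla^2\sqrt V/\sqrt V$, that is,
\[ \Ric_{g_S}+\nabla^2\varphi=d\varphi^2 .\]
On functions of $r$ we have $\Delta_\varphi v=r^{1-q}(r^{q-1}Vv')'$. This gives $\Delta_\varphi\varphi=0$, and for $v:=r^{-1/2}$,
\[ -\Delta_\varphi v=\tfrac12\big(q-\tfrac52\big)r^{-5/2}+\tfrac14r^{-1/2-q}\geq\tfrac14r^{-5/2},\qquad |\nabla v|^2\leq\tfrac14r^{-5/2}.\]
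Set $u:=\eta(\varphi+v)$ and $\psi:=\varphi+(k-2)u$. By (\ref{conformal}),
\[ \Ric(g_0,\psi)=d\varphi^2-(k-2)\,du^2-2\,du\,d\varphi-\tfrac12\,d\psi^2-\eta(\Delta_\varphi v)\,g_S .\]
The first four terms add up to $(\frac12+O(\eta))\,d\varphi^2+O(\eta)\,d\varphi\,dv+O(\eta^2)\,dv^2$, with constant coefficients depending only on $k$ and $\eta$. For small $\eta$, this is at least $-C(k)\eta^2dv^2$. Since $g_S\geq g_E$, we get (ii) for small $\eta$.

The level sets of $r$ have metric $e^{2u}(dx^2+r^2g_{\mathbb{S}^{q-1}})$, so (iii) holds if $u'(r_0)<-1/r_0$. This is true for $r_0$ close to $1$, because $\varphi'\to-\infty$ as $r\to1$. Property (i) is immediate from the formulas.
\end{proof}

\subsection{Cutting out a tube}

\begin{lem}\label{surgery}
\rm Let $(g,\varphi)$ be a $c$-admissible structure on $W$, and $Z\subset W$ a properly embedded disc of codimension $q\geq3$, transverse to $\partial W$. Then the complement of an open tubular neighborhood of $Z$ carries $c$-admissible structures whose metrics converge to $(W,g)$ in the Gromov--Hausdorff sense.
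\end{lem}

\begin{proof}
After an isotopy, $Z$ meets $\partial W$ orthogonally. Extend $W$, $Z$, $g$, $\varphi$ slightly past the boundary, and let $r$ be the distance to $Z$. Take $r_0,\eta,u,w,\psi$ from Lemma \ref{model} with $k=\dim W$. We will choose the following data, in this order:
\begin{itemize}
\item a large constant $\Lambda$;
\item a smooth function $\sigma$ with $\Lambda|\sigma|\leq\eta$ that vanishes on $\partial W$ and has outward normal derivative $1$ there (note that $\sup|\sigma|$ can be as small as we like);
\item a small radius $r_1$, and a cutoff $\chi(r)\in[0,1]$ equal to $1$ for $r\leq r_1$ and to $0$ for $r\geq2r_1$;
\item a small number $m>0$.
\end{itemize}
On $W_m:=W\cap\{r\geq mr_0\}$ define $t:=(m/r)^{1/2}<1$ and
\[ \tilde g:=e^{2\chi\,(u(r/m)+\Lambda\sigma t)}\big(g+\chi\,w(r/m)\,dr^2\big),\qquad \tilde\varphi:=\varphi+\chi\,\psi(r/m).\]
Below, $C$ denotes constants that do not depend on these four choices. As $m\to0$, the pair $(\tilde g,\tilde\varphi)$ converges smoothly to $(g,\varphi)$ on compact subsets of $W\setminus Z$. So the curvature and convexity conditions only have to be checked where $r\leq r_1$.

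\medskip
\noindent\textit{Curvature.} Fix $p\in W_m$ with $r(p)\leq r_1$, and evaluate $r$ and $t$ at $p$. Take Fermi coordinates $(x,y)$ along $Z$ that are centered and orthonormal at the foot point of $p$, so that the distance to $Z$ is $|y|$. Dilate these coordinates and both metrics by the factor $1/r$.

Let $J_0$ be the $2$-jet at $p$ of $(g,\varphi-\varphi(p))$ after this dilation. It is within $Cr$ of the jet $J_E$ of $(g_E,0)$. Let $J_1$ be the $2$-jet at $p$ of the three functions $u,w,\psi$ in the definition of $(\tilde g,\tilde\varphi)$. By Lemma \ref{model}(i), $|J_1|\leq Ct$.

Ignore the term $\Lambda\sigma t$ for a moment. Then $\Ric(\tilde g,\tilde\varphi)-\Ric(g,\varphi)$ at $p$ is a smooth function $Q(J_0,J_1)$ of jets that range over a fixed compact set, and $Q(J_0,0)=0$. Hence
\[ |Q(J_0,J_1)-Q(J_E,J_1)|\leq C\,|J_0-J_E|\,|J_1|\leq Crt .\]
Lemma \ref{model}(ii) and scaling give $Q(J_E,J_1)\geq\frac{\eta}{8}\,t\,g_E$. The $2$-jet of the term $\Lambda\sigma t$ has size at most $C\Lambda(\sup|\sigma|+C_\sigma r)\,t$, where $C_\sigma$ depends on $\sigma$. So for any $\Lambda$, we can take $\sup|\sigma|$ and then $r_1$ small enough that, in the original scale,
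\[ \Ric(\tilde g,\tilde\varphi)\geq\Ric(g,\varphi)+\tfrac{\eta}{16}\,t\,r^{-2}g .\]
Since $|\tilde g-g|\leq Ct$, this gives $\Ric(\tilde g,\tilde\varphi)>c\,\tilde g$ if $r_1$ is small.

\medskip
\noindent\textit{The old boundary.} Now let $p\in\partial W$, and use the same dilated coordinates. As $Z$ meets $\partial W$ orthogonally, the $2$-jet of $\partial W$ at $p$ is within $Cr$ of that of a hyperplane whose normal lies in $\mathbb{R}^{k-q}$. Such a hyperplane is totally geodesic for every metric of the form $e^{2u(|y|)}(g_E+w(|y|)\,d|y|^2)$.

Ignore again the term $\Lambda\sigma t$. The change in the second fundamental form is a smooth function of the jets. It vanishes when $J_1=0$, and also when the metric is Euclidean and the hypersurface is such a hyperplane. As before, it is at most $Crt$ after dilation, and so at most $Ct$ in the original scale.

The factor $e^{2\Lambda\sigma t}$ equals $1$ on $\partial W$. It adds $\Lambda t\,|\tilde\nabla\sigma|\,\tilde g\geq C^{-1}\Lambda t\,g$ to the second fundamental form. Thus
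\[ \II_{\tilde g}\geq\II_g+(C^{-1}\Lambda-C)\,t\,g ,\]
and we choose $\Lambda:=C^2$.

\medskip
\noindent\textit{The new boundary and the corner.} After dilation by $1/m$, a neighborhood of any point of $\{r=mr_0\}$ approaches the model as $m\to0$, up to an error of size $C\Lambda\sup|\sigma|$ in $C^2$. By Lemma \ref{model}(iii), this face is strictly convex if $\sup|\sigma|$ and $m$ are small.

The two faces of $W_m$ meet transversally. Let $\zeta_1,\zeta_2$ be defining functions for them, negative on the side of $W_m$. Replacing $\zeta_j$ by $e^{A\zeta_j}-1$ with $A$ large, we can assume that its Hessian is positive definite near the corresponding face. Replace $\max\{\zeta_1,\zeta_2\}$ by a smooth convex function of $(\zeta_1,\zeta_2)$ whose partial derivatives are non-negative and add up to $1$, and which agrees with the maximum unless $|\zeta_1-\zeta_2|$ is very small. The resulting function has nonzero gradient and positive definite Hessian near the corner. Its zero set rounds the corner to a strictly convex boundary, and this changes distances as little as we like.

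\medskip
\noindent\textit{Convergence.} Since $u(r/m)\geq\eta t\geq\Lambda|\sigma|t$, we have $g\leq\tilde g\leq Cg$. For each small $\tau>0$, every point of $W_m$ can be joined in $W_m$ to $\{r\geq\tau\}$ by a curve of length at most $C\tau$. Also, since $q\geq 2$, two points of $W\setminus Z$ are joined in $W\setminus Z$ by curves of $g$-length arbitrarily close to their distance. As $\tilde g\to g$ away from $Z$, it follows that $(W_m,\tilde g)$ converges to $(W,g)$.
\end{proof}

\subsection{Closing the boundary}

\begin{lem}\label{closing}
\rm Let $(g,\varphi)$ be a $c$-admissible structure on a manifold $W$ with nonempty boundary, and let $N\geq2$. Then $\partial(W\times\mathbb{D}^{N+1})$ carries metrics with $\Ric>c$ that converge to $(W,g)$.
\end{lem}

\begin{proof}
Consider the following inequality for a positive function $F$:
\begin{equation}\label{linear}
N\,\nabla^2F<F\,(\Ric_g-cg).
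\end{equation}
It holds for $F_0:=e^{-\varphi/N}$, because $-N\nabla^2F_0/F_0=\nabla^2\varphi-d\varphi^2/N$ and $N\geq2$.

Near the boundary set $\zeta:=d-d^2$, where $d$ is the distance to $\partial W$. By strict convexity, $\nabla^2\zeta\leq-\lambda g$ on a collar for some $\lambda>0$. There we have $\nabla^2\sqrt\zeta/\sqrt\zeta\leq-\lambda g/(2\zeta)$. Hence on a smaller collar $\{0<\zeta\leq\tau_0\}$, the function $F_1:=A\sqrt\zeta$ satisfies (\ref{linear}) for every $A>0$. Fix $A$ with $A\sqrt{\tau_0}>2\max F_0$.

Let $\mu$ be a smooth concave function with $\mu(s)=s$ for $s\leq1/2$ and $\mu(s)=1$ for $s\geq2$. Define $F:=F_0\,\mu(F_1/F_0)$ on the collar and $F:=F_0$ elsewhere. On the collar, $F$ is a concave, non-decreasing, $1$-homogeneous function of $(F_0,F_1)$. So $F$ satisfies (\ref{linear}) in the whole interior of $W$, and $F^2=A^2\zeta$ near $\partial W$. Set
\[ \Phi(x,v):=|v|^2-\varepsilon^2F(x)^2,\qquad M_\varepsilon:=\{\Phi=0\}\subset W\times\mathbb{R}^{N+1}.\]
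This is a smooth closed hypersurface diffeomorphic to $\partial(W\times\mathbb{D}^{N+1})$. We give it the metric induced by the product metric.

Where $F^2=A^2\zeta$, there are constants $\lambda',C>0$ such that for small $\varepsilon$,
\[ \nabla^2\Phi\geq\lambda'\varepsilon^2(g+dv^2),\qquad |\nabla\Phi|^2\leq C\varepsilon^2(\zeta+\varepsilon^2)\quad\text{on }M_\varepsilon .\]
So all principal curvatures $\kappa_j$ are at least $\lambda'\varepsilon^2/|\nabla\Phi|$. At least $N\geq2$ of them equal $2/|\nabla\Phi|$, corresponding to the directions in $\mathbb{R}^{N+1}$ orthogonal to $v$. The Gauss equation then gives, with new constants independent of $\varepsilon$,
\[ \Ric_{M_\varepsilon}\ \geq\ -C+\min_j\,\kappa_j\sum_{l\neq j}\kappa_l\ \geq\ -C+\frac{1}{C(\zeta+\varepsilon^2)} .\]
Thus there is $\tau>0$ such that $\Ric>c$ over the collar $\{\zeta\leq\tau\}$ for all small $\varepsilon$.

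Over the rest of $W$, the metric is the warped product $(g+\varepsilon^2dF^2)+\varepsilon^2F^2g_{\mathbb{S}^N}$, with $F$ bounded away from zero. As $\varepsilon\to0$, its horizontal Ricci curvature converges uniformly to $\Ric_g-N\nabla^2F/F>cg$. Its vertical Ricci curvature tends to $+\infty$, and the mixed terms vanish.

Finally, the projection $M_\varepsilon\to W$ is $1$-Lipschitz and its fibers have diameter $O(\varepsilon)$. The base metrics converge to $g$ in the interior, and points over the collar $\{\zeta\leq\tau\}$ are within $C(\tau+\varepsilon)$ of its inner boundary, for every small $\tau$. Hence $M_\varepsilon$ converges to $(W,g)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{construction}:]
The metric of $X$ with $\varphi=0$ is $c$-admissible. Removing a tubular neighborhood of the cocore of the last handle undoes the attachment of that handle. Applying Lemma \ref{surgery} once for each handle, in reverse order, we get $c$-admissible structures on $W$ arbitrarily close to $X$ in the Gromov--Hausdorff sense. Now apply Lemma \ref{closing}.
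\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{spheres}:]
(a) Here $k\geq3$. If $k\geq6$, Theorem \ref{smale} shows that $X$ is obtained from a disc $W$ by attaching handles of index at least $3$. If $k\leq5$, then $X$ is a homotopy sphere by Poincar\'e duality, and we let $W$ be the complement of an open ball.

In both cases $W$ is contractible. For $N:=n-k\geq2$, the manifold $W\times\mathbb{D}^{N+1}$ has dimension at least $6$ and simply connected boundary, so it is a disc by Theorem \ref{smale}. Its boundary is the standard $\mathbb{S}^n$, and Proposition \ref{construction} gives the metrics.

(b) Let $P\to X$ be the principal torus bundle whose Euler classes form a basis of $H^2(X;\mathbb{Z})$. The boundary map from $\pi_2(X)\cong H_2(X;\mathbb{Z})$ to the fundamental group of the fiber is an isomorphism, so $P$ is $2$-connected. Its dimension is $k+\beta_2(X)$.

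Give $P$ a connection metric with flat fibers, and shrink the fibers. These metrics converge to $X$. Their horizontal Ricci curvature tends to that of $X$, and the other components tend to zero (\cite{besse}, Chapter 9). As $c<0$, they eventually have $\Ric>c$. Apply (a) to each of them and take a diagonal sequence.

(c) By (b), we can assume that $H_2(X;\mathbb{Z})$ has torsion, so $k\geq5$. We can also assume that $b$ is the least number of generators. The products of $X$ with small round $3$-spheres have $\Ric>c$ and converge to $X$.

By Theorem \ref{smale}, $X\times\mathbb{S}^3$ is obtained by attaching handles of index at least $3$ to a manifold $W$ that consists of a disc and $b$ handles of index $2$. By Proposition \ref{construction}, the $(k+5)$-manifold $M:=\partial(W\times\mathbb{D}^3)$ has metrics with $\Ric>c$ converging to $X$. Now $W\times\mathbb{D}^3$ is homotopy equivalent to a wedge of $b$ two-spheres, and it is obtained from a collar of $M$ by attaching handles of index at least $k+4$. So $M$ is simply connected and $H_2(M;\mathbb{Z})\cong\mathbb{Z}^b$. Apply (b) to $M$ and take a diagonal sequence.
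\end{proof}

Theorem \ref{main} and Corollary \ref{tori} both come from the next statement. It says that the degree one classes lost in the limit and the degree two classes created in the limit together account for at most the drop in dimension.

\begin{prop}\label{relative}
\rm Let $X_i\in\MR$ converge to $X$. Let $E$ be a finite dimensional space of rational $2$-cocycles on $X$, at some scale $R$, that injects into $H^2(X)$. Let $K_i$ be the kernel of $f_i^*:E\to H^2(X_i)$. Then for large $i$,
\[ \dim K_i+\beta_1(X_i)-\beta_1(X)\leq n-\dim_HX .\]
\end{prop}

\begin{proof}
Set $\rho:=\min\{1,R/1000\}$ and use the notation of Section \ref{loops}. For large $i$, each $f_i^*e$ with $e\in E$ is a cocycle at scale $500\rho$.

For $e\in K_i$, choose a $1$-cochain $\theta_e$ on $X_i$, depending linearly on $e$, with $\delta\theta_e=f_i^*e$ at some small scale depending on $i$. Choose also a space of $1$-cocycles $\omega$, at a small scale, that maps isomorphically onto $H^1(X_i)$. The pairs $(e,\theta)$ with $\theta=\theta_e+\omega$ form a vector space $V_i$ of dimension $\dim K_i+\beta_1(X_i)$.

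For $o\in X_i$ and $y,z\in B_o$, set $a_o(y,z):=f_i^*e\,(o,y,z)$. The identity $\delta f_i^*e=0$ shows that $\delta a_o=f_i^*e$ on $B_o$, and that on $B_o\cap B_{o'}$ the difference $a_o-a_{o'}$ is the coboundary of the function $f_i^*e\,(o,o',\cdot)$. So $\theta-a_o$ is a cocycle on $B_o$ at a small scale. We define the \textit{period} of $(e,\theta)$ on a loop $\gamma\subset B_o$ as
\[ \int_\gamma(\theta-a_o)\in\mathbb{Q}.\]
It does not depend on the choice of $o$, it is linear in $(e,\theta)$, and it depends only on the class of $\gamma$ in $L_o$.

\begin{center}
\begin{minipage}{0.9\textwidth}
\textbf{Claim:} Let $\varepsilon'\in(0,\rho]$. For large $i$ and all $x\in X_i$, the elements of $V_i$ whose periods vanish on all loops at $x$ of length less than $\varepsilon'$ form a subspace of dimension at most $\beta_1(X)$.
\end{minipage}
\end{center}

Let $(e,\theta)$ be such an element. If $d(o,x)<\rho$, then by Lemma \ref{propagation} each sufficiently short loop at $o$ has a nonzero multiple in $L_o$ that is represented by a loop at $x$ of length less than $\varepsilon'$. So its period vanishes. Every point of $X_i$ is reached from $x$ in at most $D/\rho+1$ steps of this kind. Hence there is $\varepsilon\in(0,\rho]$, depending only on $n,c,D,\rho,\varepsilon'$, such that the periods vanish on all loops in $X_i$ of length less than $\varepsilon$.

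For $d(y,z)<\varepsilon/3$, choose a minimizing geodesic $\gamma$ from $y$ to $z$ and a point $o\in B(y,\rho)$, and set
\[ \theta'(y,z):=a_o(y,z)+\int_\gamma(\theta-a_o).\]
This does not depend on $o$, since the cochains $a_o$ differ by coboundaries. It does not depend on $\gamma$, since geodesic bigons have period zero. It agrees with $\theta$ at small scales. Geodesic triangles of diameter less than $\varepsilon/3$ also have period zero, so $\delta\theta'=f_i^*e$ at scale $\varepsilon/3$.

The scale $\varepsilon/3$ does not depend on $i$. So for large $i$, the cochain $h_i^*\theta'$ is defined at scale $\varepsilon/4$, and $\delta h_i^*\theta'=h_i^*f_i^*e$. By Lemma \ref{scale}(i), $e$ is trivial in $H^2(X)$, and therefore $e=0$. Then $\theta'$ is a cocycle. By Lemma \ref{scale}(i) again, the class of $\theta$ in $H^1(X_i)$ is that of $f_i^*h_i^*\theta'$. It thus lies in $f_i^*H^1_{\varepsilon/4}(X)$, which has dimension at most $\beta_1(X)$ by Lemma \ref{scale}(ii). This proves the claim.

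Let $\ell$ be the least integer greater than $n-\dim_HX$. It is positive, since $\dim_HX\leq n$ by the Bishop--Gromov inequality. If the proposition fails, we can pass to a subsequence with $\dim V_i-\beta_1(X)\geq\ell$.

Fix $\varepsilon'\in(0,\rho]$, let $i$ be large, and take $o\in X_i$ and $x\in B(o,\rho)$. By the claim, the loops at $x$ of length less than $\varepsilon'$ give at least $\ell$ independent linear functionals on $V_i$. So they include $\ell$ independent elements of $L_o$, and Lemma \ref{packing} applies to $B(o,\rho)$. Since $X_i$ is covered by a bounded number of such balls, its $\varepsilon'$-separated subsets have at most $C(\varepsilon')^{\ell-n}$ points, with $C$ independent of $\varepsilon'$ and $i$.

The same bound then holds for the $2\varepsilon'$-separated subsets of $X$. As $\varepsilon'$ is arbitrary, $\dim_HX\leq n-\ell$, which contradicts the choice of $\ell$.
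\end{proof}

\begin{proof}[Proof of Theorem \ref{main}:]
Every finite dimensional subspace of $H^2(X)$ is represented by a space $E$ as in Proposition \ref{relative}. Since $\dim K_i\geq\dim E-\beta_2(X_i)$, for large $i$ we get
\[ \dim E-\beta_1(X)+\dim_HX\leq\beta_2(X_i)-\beta_1(X_i)+n .\]
Take the lower limit in $i$, and then the supremum over $E$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{classification}:]
The spheres have dimension at least $k\geq 2$, so their limit is simply connected by Theorem \ref{pi1}. The converse and the upper bound on $n(X)$ follow from Theorem \ref{spheres}, applied with any negative $c$ smaller than the Ricci curvature of $X$. The lower bound is Theorem \ref{main}, as $\beta_1(\mathbb{S}^n)=\beta_2(\mathbb{S}^n)=0$ for $n\geq3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tori}:]
Set $k:=\beta_1(X)$. Proposition \ref{relative} with $E=0$ gives $\dim_HX\leq k$.

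Let $\mathbb{F}$ be any field and $\ell:=\dim H^1(X;\mathbb{F})$. Represent a basis of $H^1(X;\mathbb{F})$ by cocycles at a common scale. By Lemma \ref{scale}(ii), for large $i$ their pullbacks are independent in $H^1(X_i;\mathbb{F})$. Since $X_i$ is a torus, the product of the pullbacks is nonzero. If the product of the cocycles vanished in $H^\ell(X;\mathbb{F})$, it would vanish at some fixed scale, and hence in $X_i$ for large $i$. So $H^\ell(X;\mathbb{F})\neq0$. Writing $\dim_{top}$ for topological dimension, we get from (\cite{HW}, Chapters VII and VIII) that
\[ \dim H^1(X;\mathbb{F})\leq\dim_{top}X\leq\dim_HX\leq k .\]
For $\mathbb{F}=\mathbb{Q}$, this shows that both dimensions equal $k$. By Theorem \ref{pi1}, $\pi_1(X)$ is a finitely generated abelian group of rank $k$. Taking $\mathbb{F}=\mathbb{Z}/p$ for each prime $p$ shows that it has no torsion.

To compute $\beta_2(X)$ we can assume $k\geq1$. Let $A_i\subset H^1(X_i)$ be the $k$-dimensional pullback of $H^1(X)$, and take $E$ as in Proposition \ref{relative}. That proposition gives $K_i=0$ for large $i$. Since $H^{k+1}(X)=0$, for large $i$ each class in $f_i^*E$ annihilates $\Lambda^{k-1}A_i$ in the exterior algebra $H^*(X_i)$. This forces $f_i^*E\subset\Lambda^2A_i$, so $\beta_2(X)\leq\binom k2$. Products of degree one classes give the reverse inequality.

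Finally, assume $X$ is a topological manifold. It has dimension $k$ and $H^k(X)\neq0$, so it is closed and orientable. For large $i$, take $f_i$ continuous. It induces a surjection $\mathbb{Z}^n\to\mathbb{Z}^k$, so there is a map $X_i\to\mathbb{T}^{n-k}$ that together with $f_i$ gives a map
\[ F:X_i\to X\times\mathbb{T}^{n-k} \]
inducing an isomorphism of fundamental groups. As $X_i$ is aspherical, $F$ has a left homotopy inverse. Hence it has degree $\pm1$, and so it induces a surjection on the homology of the universal covers (\cite{wall}, Lemma 2.2). It follows that $X$ is aspherical, and thus homotopy equivalent to $\mathbb{T}^k$. A closed topological manifold homotopy equivalent to a torus is homeomorphic to it. This is due to Hsiang--Wall and Kirby--Siebenmann for $k\geq5$ \cite{KS}, to Freedman--Quinn for $k=4$ \cite{FQ}, follows from geometrization for $k=3$, and is classical for $k\leq2$.
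\end{proof}

\end{document}
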